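\documentclass[10pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\andd}{\quad\text{and}\quad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Hausdorff Measure and Space-Filling Maps to Carnot Groups}
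\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\small
A Peano curve fills a cube with the largest H\"older exponent that a count of dimensions allows. Arnold asked whether the same is true of maps from a square onto a cube, and this was recently confirmed for cubes of all dimensions. For a general domain, the count only says that a certain Hausdorff measure must be positive. For a nonabelian target such as a Heisenberg group, a second constraint appears, because H\"older maps of large exponent are forced to be horizontal.

In this article, we show that below a threshold which depends on the target, Hausdorff measure is the only obstruction. A compact doubling metric space has an $\alpha$-H\"older image with nonempty interior in a Carnot group of homogeneous dimension $Q$ if and only if its $\alpha Q$-dimensional measure is positive. This holds for all $\alpha<1$ in Euclidean space, for $\alpha<1/s$ in step $s$, and for $\alpha<\frac{n+1}{n+2}$ in the Heisenberg group $\He^n$, where it fails for every $\alpha>\frac{n+1}{n+2}$. As a consequence, we solve Arnold's problem in all Heisenberg groups: the $m$-cube fills a ball of $\He^n$ with the sharp exponent $\frac{m}{2n+2}$ if and only if $m\le 2n$.
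\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Cubes}\label{ssec:cubes}

Continuous maps can raise dimension, and H\"older regularity controls by how much. A map $f:X\to Y$ between metric spaces is \emph{$\alpha$-H\"older with constant $H$} if $d_Y(f(x),f(x'))\le H\,d_X(x,x')^\alpha$ for all $x,x'\in X$. For such a map and any $Q>0$, the Hausdorff measures satisfy
\begin{align}\label{eq:volume}
\cH^{Q}(f(X))\le C\,H^Q\,\cH^{\alpha Q}(X).
\end{align}
Thus a map from $[0,1]^m$ onto $[0,1]^n$ has exponent at most $m/n$. For $m=1$, the classical space-filling curves attain this value. Arnold~\cite[Problem 1988-5]{arnold} asked whether it is attained for $m=2$ and $n=3$, and his question was answered in 2026.

\begin{theorem}[\cite{badger_palmer,shchepin}]\label{thm:intro_arnold_known}
For all $1\le m<n$, there is an $\frac mn$-H\"older map from $[0,1]^m$ onto $[0,1]^n$.
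\end{theorem}

Behind this lies a more general question: \emph{is~\eqref{eq:volume} the only obstruction to mapping a compact space $X$ onto a cube?} For Lipschitz maps the question goes back to Kolmogorov, and the answer is negative. Vitushkin, Ivanov and Mel'nikov~\cite{vim} found a compact planar set of positive length which has no Lipschitz map onto a segment. On the other hand, the answer is positive when there is dimension to spare.

\begin{theorem}[\cite{kmz}]\label{thm:intro_kmz}
Let $0<\alpha\le 1$. Every compact metric space of Hausdorff dimension strictly greater than $\alpha n$ admits an $\alpha$-H\"older map onto $[0,1]^n$.
\end{theorem}

This leaves the critical case $\dim X=\alpha n$ with $\alpha<1$, of which Arnold's problem is one instance. The proof of Theorem~\ref{thm:intro_kmz} passes to a totally disconnected subset of slightly smaller dimension, and in the critical case no dimension can be given up.

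\subsection{Carnot Groups}\label{ssec:intro_carnot}

The same questions make sense when the target is a Carnot group $G$ with its Carnot--Carath\'eodory distance. Haar measure on $G$ is a multiple of $\cH^Q$, where $Q$ is the homogeneous dimension. We call a map to $G$ \emph{space-filling} if its image has nonempty interior. By~\eqref{eq:volume}, a space-filling map on $[0,1]^m$ has exponent at most $m/Q$, and \emph{Arnold's problem for $G$} asks when this exponent is attained.

The basic nonabelian examples are the Heisenberg groups $\He^n$, which have topological dimension $2n+1$ and $Q=2n+2$. Their last coordinate records the symplectic area swept out by the other $2n$. If a map to $\He^n$ has exponent greater than $\frac12$, then along every segment this coordinate is a Young integral of the others. On a domain of dimension at least two, the other coordinates must therefore enclose zero area around every rectangle. In particular, such maps cannot be chosen one coordinate at a time, averaged, or glued with a partition of unity. This constraint is active in Arnold's problem as soon as $m>n+1$.

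\subsection{Contributions}

In this article, we treat the critical case for all compact doubling spaces, with Euclidean and Carnot targets. We have two main results.
\begin{enumerate}
\item A \emph{space-filling theorem}, which says that~\eqref{eq:volume} is the only obstruction in an explicit range of exponents. For doubling spaces and $\alpha<1$, it supplies the endpoint of Theorem~\ref{thm:intro_kmz}, and it contains Theorem~\ref{thm:intro_arnold_known}.
\item The \emph{threshold for Heisenberg groups}, which gives a complete answer to Arnold's problem for every $\He^n$.
\end{enumerate}

\subsubsection{The Space-Filling Theorem}
A metric space is \emph{doubling} if every ball can be covered by a bounded number of balls of half the radius. Subsets of Euclidean spaces and of Carnot groups are examples. The following result is proved as Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

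\begin{theorem}\label{thm:intro_main}
Let $G$ be a Carnot group of step $s$ and homogeneous dimension $Q$. Suppose that
\[
0<\alpha<\frac1s,\qquad\text{or that}\qquad G=\He^n\ \text{ and }\ 0<\alpha<\frac{n+1}{n+2}.
\]
Then a compact doubling metric space $X$ admits a space-filling $\alpha$-H\"older map to $G$ if and only if $\cH^{\alpha Q}(X)>0$.
\end{theorem}

For $G=\R^n$ and any $\alpha<1$, this says that $X$ has an $\alpha$-H\"older map onto $[0,1]^n$ exactly when $\cH^{\alpha n}(X)>0$. We do not assume that $X$ is self-similar or Ahlfors regular. For instance, every compact set of positive area in the plane has a $\frac23$-H\"older map onto the three-dimensional cube. The example of~\cite{vim} shows that $\alpha=1$ cannot be included.

\subsubsection{The Threshold for Heisenberg Groups}
The exponent $\frac{n+1}{n+2}$ cannot be raised. For every larger $\alpha$, we show in Theorem~\ref{thm:obstruction} that the conclusion of Theorem~\ref{thm:intro_main} fails for the product of $[0,1]^{n+1}$ with a suitable second factor. For cubes, the two results leave no case undecided; see Corollary~\ref{cor:arnold}.

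\begin{theorem}\label{thm:intro_heis}
Let $m,n\ge1$. There is a space-filling $\frac{m}{2n+2}$-H\"older map $[0,1]^m\to\He^n$ if and only if $m\le 2n$.
\end{theorem}

We record two further consequences. Every Carnot group with $Q\ge 2$ contains a space-filling surface with the sharp exponent $2/Q$ (Corollary~\ref{cor:square}). Moreover, $\frac{n+1}{n+2}$ is the supremum of the exponents of H\"older maps $\R^{n+1}\to\He^n$ of bounded multiplicity (Corollary~\ref{cor:multiplicity}).

\subsection{Related Work}

The closest earlier results are those of Badger and Palmer~\cite{badger_palmer} and Shchepin~\cite{shchepin}, who solved Arnold's problem by explicit constructions for Euclidean cubes. Theorem~\ref{thm:intro_kmz} is the theorem of Keleti, M\'ath\'e and Zindulka~\cite{kmz} applied to the metric $d_X^\alpha$, and it relies on the ultrametric subsets of Mendel and Naor~\cite{mendel_naor}. For general targets, including Carnot groups, Haj\l asz and Tyson~\cite{hajlasz_tyson} built H\"older surjections from cubes with exponents below the critical one, following Kaufman~\cite{kaufman}. To our knowledge, the critical exponent has not previously been reached for general doubling domains, nor for cubes of dimension greater than $n+1$ mapping to $\He^n$.

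The number $\frac{n+1}{n+2}$ comes from Gromov's dimension comparison for contact manifolds~\cite{gromov}, which is the source of our obstruction. We combine it with a blow-up argument of the kind used by David and Semmes~\cite{david_semmes} to produce regular maps. In the other direction, Wenger and Young~\cite{wenger_young} constructed topologically nontrivial maps to $\He^1$ with every exponent below $\frac23$, by iterating an equivariant cellular map obtained from filling inequalities. Section~\ref{ssec:heis_extension} carries out their method in $\He^n$, using Young's filling inequalities~\cite{young_filling,young_high}.

Such maps collapse large parts of their domain. The new ingredient here is a refinement step which spreads a measure \emph{exactly} uniformly in spite of this collapse, so that no fraction of the mass is lost from one scale to the next. Two of its tools are borrowed. Random partitions are used to control H\"older constants, in the spirit of Lee and Naor~\cite{lee_naor}. Small flows are converted into bounded displacements through the marriage theorem, as in Laczkovich's work on uniformly spread sets~\cite{laczkovich}.

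\section{Carnot Groups and Doubling Spaces}\label{sec:prelim}

In this section, we fix notation for the targets and the domains. A few standard theorems from measure theory and probability are stated in Appendix~\ref{apx:tools}.\medskip

\textbf{Distances.} A \emph{Carnot group of step $s$} is a simply connected Lie group $G$ whose Lie algebra is $V_1\oplus\dots\oplus V_s$, with $[V_1,V_i]=V_{i+1}$, $V_s\ne0$ and $V_{s+1}=0$. We write $e$ for the identity and $\delta_t$ for the automorphism which multiplies $V_i$ by $t^i$. An inner product on $V_1$ defines the Carnot--Carath\'eodory distance $d$. It is left-invariant, proper and geodesic, and $d(\delta_ty,\delta_ty')=t\,d(y,y')$. Balls $B(y,r)$ are closed, and all metric notions in $G$ refer to $d$ unless we say otherwise.

We also fix a left-invariant Riemannian distance $d_R$ for which the layers $V_i$ are orthogonal. For $t\ge1$, the map $\delta_t$ is $t^s$-Lipschitz for $d_R$. Both distances are proper and left-invariant, so an upper bound on either one gives an upper bound on the other.\medskip

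\textbf{Measure.} Haar measure is invariant under left and right translations. We denote it by $|\cdot|$ or $dy$, and normalize it so that $|B(y,r)|=r^Q$, where $Q=\sum_i i\dim V_i$. We identify an absolutely continuous measure with its density.\medskip

\textbf{Cells.} For $r>0$, take a maximal $\frac r2$-separated subset of $G$ and assign each point of $G$ to a nearest element, breaking ties by a fixed enumeration. This partitions $G$ into Borel sets, which we call \emph{$r$-cells}. Each $r$-cell $p$ satisfies
\begin{align}\label{eq:cells}
\diam p\le r\andd (r/4)^Q\le|p|\le r^Q.
\end{align}
In particular, the number of $r$-cells meeting a ball is bounded in terms of $Q$, $r$ and the radius.\medskip

\textbf{Interpolation.} For $t\in[0,1]$, put
\[
\xi^t\coloneqq\exp(t\log\xi)\andd [y,y']_t\coloneqq y\,(y^{-1}y')^t.
\]
The second expression is smooth, equals $y$ at $t=0$ and $y'$ at $t=1$, and commutes with left translations. Hence, on the set where $d(y,y')\le A$, it stays within a bounded distance of $y$ and is $d_R$-Lipschitz in $(y,y',t)$, with constants depending only on $A$ and $G$.\medskip

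\textbf{Heisenberg Groups.} The group $\He^n$ is $\R^n\times\R^n\times\R$ with
\[
(a,b,c)(a',b',c')=(a+a',\,b+b',\,c+c'+a\cdot b')\andd \delta_t(a,b,c)=(ta,tb,t^2c).
\]
The integer points form a torsion-free cocompact lattice $\Gamma$, and $\delta_N\Gamma\subset\Gamma$ for every positive integer $N$.\medskip

\textbf{Partitions of Unity.} Let $X$ be a compact doubling space and let $V\subset X$ be a maximal $\frac14$-separated set. The functions $(\frac12-d_X(\cdot,v))_+$, for $v\in V$, have sum at least $\frac14$. Dividing by the sum gives a finite partition of unity $(\phi_v)_{v\in V}$. Writing $X_v\coloneqq\{\phi_v>0\}$, we have
\begin{align}\label{eq:pou}
v\in X_v,\qquad \diam X_v\le1,\qquad \sum_v\one_{X_v}\le D,\qquad \phi_v\text{ is $L$-Lipschitz},
\end{align}
where $D$ and $L$ depend only on the doubling constant. That constant is unchanged when $d_X$ is multiplied by a positive number.

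\section{H\"older Extension}\label{sec:extension}

In this section, we construct a substitute for convex combinations in $G$. We first derive a H\"older extension property from the existence of a suitable approximation to a dilation. We then construct such approximations in Heisenberg groups, and finally use the extension property to fill simplices.

\begin{definition}
Let $0<\beta\le1$. The group $G$ has the \emph{$\beta$-extension property} if for every $k$ there is a constant $C_k$ such that every $\beta$-H\"older map with constant $H$ from a nonempty compact set $Z\subset\R^k$ to $G$ extends to a $\beta$-H\"older map $\R^k\to G$ with constant $C_kH$.
\end{definition}

\subsection{Approximate Dilations}

\begin{proposition}\label{prop:extension}
Let $1<N\le\lambda$. Suppose there are a map $E:G\to G$ and a constant $C$ such that
\begin{enumerate}
\item $d(E(y),\delta_Ny)\le C$ for all $y\in G$, and
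\item for all $j\ge0$, the iterate $E^j$ is $C\lambda^j$-Lipschitz for $d_R$.
\end{enumerate}
Then $G$ has the $\beta$-extension property for $\beta=\log N/\log\lambda$.
\end{proposition}

\begin{proof}
By (1), consecutive terms of the sequence $\delta_{N^{-j}}\circ E^j$ are within distance $CN^{-j-1}$. They converge uniformly to a map $h$ such that
\begin{align}\label{eq:conjugacy}
\sup_y d(h(y),y)<\infty\andd h\circ E=\delta_N\circ h.
\end{align}
If $d_R(y,y')\le\lambda^{-j}$ with $j\ge0$, then $E^jy$ and $E^jy'$ are a bounded distance apart by (2). By~\eqref{eq:conjugacy}, the distance $d(h(y),h(y'))=N^{-j}d(h(E^jy),h(E^jy'))$ is at most a constant times $N^{-j}=\lambda^{-j\beta}$. Therefore, for every $A$,
\begin{align}\label{eq:h_holder}
d(h(y),h(y'))\le C_A\,d_R(y,y')^\beta\qquad\text{whenever } d_R(y,y')\le A.
\end{align}

Now let $f:Z\to G$ be $\beta$-H\"older. After a dilation of $G$, we may take its constant to be $1$. In the rest of the proof, $C$ denotes constants which may depend on $k$, but not on $Z$, $f$ or $j$. Let $\pi(x)$ be a point of $Z$ nearest to $x\in\R^k$, and set $f_j\coloneqq\delta_{N^j}\circ f\circ\pi$ for $j\in\Z$. If $x$ and $x'$ are within $A\lambda^{-j}$ of $Z$ and of each other, then $d(f_j(x),f_j(x'))\le(3A)^\beta$.

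Let $g_j$ agree with $f_j$ on the grid $\lambda^{-j}\Z^k$, and extend it to $\R^k$ by applying $[\cdot,\cdot]_t$ in the $k$ coordinate directions, one after another. When $\dist(x,Z)\le\lambda^{1-j}$ and $|x-x'|\le\lambda^{1-j}$, we obtain
\[
d(g_j(x),f_j(x))\le C\andd d_R(g_j(x),g_j(x'))\le C\lambda^j|x-x'|.
\]
Consider the shell $A_j\coloneqq\{\lambda^{-j-1}\le\dist(\cdot,Z)\le\lambda^{-j}\}$. On it, both $E\circ g_j$ and $g_{j+1}$ are within distance $C$ of $f_{j+1}$. Let $t_j$ be the affine function of $\dist(\cdot,Z)$ which is $0$ at distance $\lambda^{-j}$ and $1$ at distance $\lambda^{-j-1}$. Define $F=f$ on $Z$, and
\[
F(x)\coloneqq\delta_{N^{-j-1}}\,h\Big(\big[E(g_j(x)),\,g_{j+1}(x)\big]_{t_j(x)}\Big)\qquad\text{for }x\in A_j.
\]
At distance $\lambda^{-j}$ from $Z$, the formulas for $A_j$ and $A_{j-1}$ both give $\delta_{N^{-j}}h(g_j(x))$, by~\eqref{eq:conjugacy}. So $F$ is well defined. By~\eqref{eq:conjugacy} and~\eqref{eq:h_holder},
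\begin{align}
d(F(x),f(\pi(x)))&\le C\dist(x,Z)^\beta&&\text{for all }x,\label{eq:far}\\
d(F(x),F(x'))&\le CN^{-j}(\lambda^j|x-x'|)^\beta=C|x-x'|^\beta&&\text{for }x,x'\in A_j,\ |x-x'|\le\lambda^{-j}.\label{eq:near}
\end{align}
Take distinct points $x,x'$ with $\dist(x',Z)\le\dist(x,Z)$. If $|x-x'|\le\lambda^{-1}(1-\lambda^{-1})\dist(x,Z)$, then they lie in the same shell or in adjacent shells. In the latter case the segment between them meets the common boundary. Thus~\eqref{eq:near}, used at most twice, gives the H\"older bound. Otherwise both points are within $C|x-x'|$ of $Z$, and the bound follows from~\eqref{eq:far}.
\end{proof}

Taking $E=\delta_2$, $N=2$ and $\lambda=2^s$, we obtain the following.

\begin{corollary}\label{cor:step}
Every Carnot group of step $s$ has the $\frac1s$-extension property.
\end{corollary}

\subsection{Extension in Heisenberg Groups}\label{ssec:heis_extension}

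To pass the exponent $\frac12$, we need a map $E$ which stretches much less than $\delta_N$. The construction follows~\cite{wenger_young}.

Fix a smooth $\Gamma$-invariant triangulation $T$ of $\He^n$, with skeleta $T^k$. We give $T$ the path metric in which every simplex is regular with unit edges. This metric is bi-Lipschitz equivalent to $d_R$. The \emph{mass} of an integral simplicial chain is the sum of the absolute values of its coefficients. For $2\le k\le 2n+1$, put
\[
a_k\coloneqq\frac{k}{k-1}\ \text{ if }k\le n,\qquad a_{n+1}\coloneqq\frac{n+2}{n},\qquad a_k\coloneqq\frac{k+1}{k}\ \text{ if }k\ge n+2.
\]
We use the following known filling inequalities, in their simplicial form.

\begin{theorem}[\cite{epstein,allcock,young_filling,young_high}]\label{thm:filling}
There is a constant $C$ with the following properties.
\begin{enumerate}
\item Every edge loop of length $\ell$ is, in $\pi_1(T^1)$, a product of at most $C\ell^{a_2}$ conjugates of boundaries of oriented triangles.
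\item For $3\le k\le2n+1$, every integral $(k-1)$-cycle of mass $\ell$ bounds an integral $k$-chain of mass at most $C\ell^{a_k}$.
\end{enumerate}
\end{theorem}

Part (1) is the cubic bound on the Dehn function for $n=1$~\cite{epstein} and the quadratic bound for $n\ge2$~\cite{allcock}. Part (2) is due to Young~\cite{young_filling,young_high}.

\begin{proposition}\label{prop:heis_extension}
The group $\He^n$ has the $\beta$-extension property for values of $\beta$ arbitrarily close to $\frac{n+1}{n+2}$.
\end{proposition}

\begin{proof}
Let $w_1=1$ and $w_k=a_kw_{k-1}$. Thus $w_k=k$ for $k\le n$ and $w_k=k+1$ for $k>n$, and the largest value of $w_k/k$ is $\frac{n+2}{n+1}$. Fix an integer $N\ge2$. In this proof, constants denoted by $C$ or $c$ do not depend on $N$.\medskip

\textbf{Step 1: A cellular map.} We construct a Lipschitz map $E:T\to T$ such that $E(T^k)\subset T^k$ and $E(\gamma y)=\delta_N(\gamma)E(y)$ for $\gamma\in\Gamma$, with the following property.
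\begin{itemize}
\item[($*$)] Every $k$-simplex $\sigma$ with $k\ge1$ contains at most $CN^{w_k}$ homothetic copies of itself with disjoint interiors. Each is mapped onto a $k$-simplex of $T$ by a similarity of ratio at most $CN^{w_k/k}$, and the rest of $\sigma$ is mapped into $T^{k-1}$.
\end{itemize}
The group $\Gamma$ acts freely on simplices with finitely many orbits, so we only need to define $E$ on one simplex in each orbit. Send a vertex $v$ to a vertex within distance $C$ of $\delta_Nv$. The images of adjacent vertices are then joined by an edge path of length at most $CN$, and we map the edge to this path at constant speed.

Suppose $E$ has been defined on $T^{k-1}$, and let $\sigma$ be an oriented $k$-simplex with $k\ge2$. By ($*$), the cycle $E_*\partial\sigma$ has mass at most $CN^{w_{k-1}}$; if $k=2$, the loop $E|_{\partial\sigma}$ has length at most $CN$. Theorem~\ref{thm:filling} fills this cycle or loop by oriented $k$-simplices $\tau_1,\dots,\tau_M$, repetitions allowed, with $M\le CN^{w_k}$. Choose disjoint homothetic copies $\sigma_1,\dots,\sigma_M$ of $\sigma$ in its interior, with ratio $c(M+1)^{-1/k}$. Map $\sigma_i$ onto $\tau_i$ by an orientation-preserving similarity.

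Let $W$ be $\sigma$ with the interiors of the $\sigma_i$ removed. We now have a map $\partial W\to T^{k-1}$, and we claim that it extends to a map $W\to T^{k-1}$. If $k=2$, then $\pi_1(W)$ is freely generated by loops around the holes whose product is the outer boundary. The extension is then given by the product formula in Theorem~\ref{thm:filling}(1). If $k\ge3$, then $T^{k-1}$ is $(k-2)$-connected, since $T$ is contractible. The only obstruction lies in
\[
H^k\big(W,\partial W;\pi_{k-1}(T^{k-1})\big)\cong H_{k-1}(T^{k-1}),
\]
and it equals $E_*\partial\sigma-\sum_i\partial\tau_i=0$. In both cases the extension takes values in a finite subcomplex. A finite complex is a Lipschitz neighbourhood retract in Euclidean space, so we can take the extension to be Lipschitz without changing it on $\partial W$. This completes the induction.\medskip

\textbf{Step 2: Its iterates.} The function $d(E(y),\delta_Ny)$ is continuous and $\Gamma$-invariant, and so it is bounded. Let
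\[
\lambda=CN^{(n+2)/(n+1)}\ge N
\]
bound all the similarity ratios in ($*$), and let $\Lambda\ge\lambda$ be a Lipschitz constant of $E$. We have no control on $\Lambda$, but it is only incurred when the dimension drops. Indeed, let $\ell_k(j)$ be the largest factor by which $E^j$ stretches the length of a path in $T^k$, with $\ell_0(j)=0$. By ($*$),
\[
\ell_k(j)\le\max\{\lambda\,\ell_k(j-1),\ \Lambda\,\ell_{k-1}(j-1)\}.
\]
Since $\ell_k(0)\le1$, induction on $j$ gives $\ell_k(j)\le(\Lambda/\lambda)^k\lambda^j$. Thus $E$ satisfies the hypotheses of Proposition~\ref{prop:extension}, with a constant depending on $N$. Finally, $\log N/\log\lambda\to\frac{n+1}{n+2}$ as $N\to\infty$.
\end{proof}

\subsection{Equivariant Simplices}

Let $\Delta^k\subset\R^{k+1}$ be the simplex of probability vectors $t=(t_0,\dots,t_k)$. In Euclidean space, the map in the next lemma can be taken to be $\sum_it_ib_i$.

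\begin{lemma}\label{lem:simplices}
Suppose $G$ has the $\beta$-extension property. There are Borel maps $\Phi:\Delta^k\times G^{k+1}\to G$, for $k\ge0$, with the following properties.
\begin{enumerate}
\item \textbf{(Faces)} We have $\Phi(1;b_0)=b_0$. If $t_i=0$, then deleting $t_i$ and $b_i$ does not change $\Phi(t;b)$.
\item \textbf{(Equivariance)} We have $\Phi(t;yb_0,\dots,yb_k)=y\,\Phi(t;b)$ for all $y\in G$.
\item \textbf{(Regularity)} The map $\Phi(\cdot\,;b)$ is $\beta$-H\"older with constant $C'_k\diam\{b_0,\dots,b_k\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $k$. Property (1) prescribes $\Phi(\cdot\,;b)$ on $\partial\Delta^k$, consistently and equivariantly. This boundary map is $\beta$-H\"older with constant at most $C\diam\{b_i\}$. This is clear for $k=1$, and for $k\ge2$ it holds because $\partial\Delta^k$ is quasiconvex. Choose $C'_k$ by the extension property. For each $b$ with $b_0=e$, the extensions satisfying (3) form a nonempty subset of $C(\Delta^k,G)$, which is compact by the Arzel\`a--Ascoli theorem. These subsets are the sections of a Borel set, so Theorem~\ref{thm:selection} selects an extension in a Borel way. Property (2) then defines $\Phi$ for all $b$.
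\end{proof}

We know almost nothing about how $\Phi$ depends on $b$. Equivariance alone shows that random vertices give a random point with bounded density.

\begin{lemma}\label{lem:density}
Let $g_0,\dots,g_k\in L^\infty(G)$ be supported in a common ball of radius $R$, and let $t\in\Delta^k$. The image of the signed measure $\prod_ig_i(b_i)\,db_i$ under $\Phi(t;\cdot)$ has a density bounded in absolute value by $(2R)^{kQ}\prod_i\|g_i\|_\infty$.
\end{lemma}

\begin{proof}
Substitute $b_i=b_0\xi_i$ for $i\ge1$, so that $\xi_i\in B(e,2R)$ and $\Phi(t;b)=b_0\,\Phi(t;e,\xi_1,\dots,\xi_k)$. Let $S\subset G$ be Borel. For fixed $\xi_1,\dots,\xi_k$, the set of $b_0$ with $\Phi(t;b)\in S$ is a right translate of $S$, and has measure $|S|$. Integrating in the $\xi_i$ gives the bound.
\end{proof}

\section{Space-Filling Maps}\label{sec:main}

We now come to the main theorem. We first reduce it to a statement about a single change of scale, and then spend the rest of the section proving that statement.

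\subsection{The Space-Filling Theorem}

\begin{theorem}\label{thm:main}
Let $G$ be a Carnot group of homogeneous dimension $Q$ with the $\beta$-extension property, and let $0<\alpha<\beta$. Let $X$ be a compact doubling metric space, and let $\mu$ be a nonzero Borel measure on $X$ such that
\begin{align}\label{eq:frostman}
\mu(A)\le(\diam A)^{\alpha Q}\qquad\text{for all Borel sets }A\subset X.
\end{align}
Then there are an $\alpha$-H\"older map $f:X\to G$ and a constant $c>0$ such that $f_\#\mu\ge c\,dy$ on $B(e,1)$. In particular, $f(X)$ contains $B(e,1)$.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $G$ and $\alpha$ be as in Theorem~\ref{thm:intro_main}, and let $X$ be a compact doubling metric space. The following are equivalent:
\begin{enumerate}
\item $\cH^{\alpha Q}(X)>0$;
\item there is an $\alpha$-H\"older map $X\to G$ whose image has nonempty interior;
\item there is an $\alpha$-H\"older map $X\to G$ whose image has positive measure.
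\end{enumerate}
For $G=\R^n$, they are also equivalent to the existence of an $\alpha$-H\"older map from $X$ onto $[0,1]^n$.
\end{corollary}

\begin{proof}
By Corollary~\ref{cor:step} or Proposition~\ref{prop:heis_extension}, the group $G$ has the $\beta$-extension property for some $\beta>\alpha$. If (1) holds, then Theorem~\ref{thm:frostman} gives a measure satisfying~\eqref{eq:frostman}, and Theorem~\ref{thm:main} gives (2). Clearly (2) implies (3), and (3) implies (1) by~\eqref{eq:volume}. In $\R^n$, we may compose with the nearest point projection onto a cube contained in the image.
\end{proof}

The quantity which we carry from scale to scale is a form of Hall's marriage condition.

\begin{definition}
Let $\mu$ be a finite Borel measure on $X$. A continuous map $f:X\to G$ \emph{$\mu$-covers} a set $\Omega\subset G$ \emph{at resolution $r$} if
\[
|S|\le\mu\{x\in X:\dist(f(x),S)\le r\}\qquad\text{for all Borel sets }S\subset\Omega.
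\]
\end{definition}

The constant in this inequality is $1$. If each change of scale cost a fixed factor, then the limit would have an exponent smaller than $\alpha$. The next proposition improves the resolution at no such cost.

\begin{proposition}[Refinement]\label{prop:refine}
Let $G$ have the $\beta$-extension property, and fix a bound on the doubling constant. There are a constant $C_0$ and, for each $N\ge2$, a number $\varepsilon_N>0$ for which the following holds. Let $X$ be a compact space with this doubling bound, and let $\mu$ be a finite Borel measure on $X$ which gives mass at most $\varepsilon_N$ to every Borel set of diameter at most $1$. Let $\varrho\ge4$, and let $f:X\to G$ be a continuous map such that
\begin{enumerate}
\item[(a)] $d(f(x),f(x'))\le1$ whenever $d_X(x,x')\le1$, and
\item[(b)] $f$ $\mu$-covers $B(e,\varrho)$ at resolution $1$.
\end{enumerate}
Then there is a map $F:X\to G$ such that
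\begin{enumerate}
\item[(A)] $d(F(x),f(x))\le C_0$ for all $x$, and $d(F(x),F(x'))\le C_0\,d_X(x,x')^\beta$ whenever $d_X(x,x')\le1$, and
\item[(B)] $F$ $\mu$-covers $B(e,\varrho-3)$ at resolution $1/N$.
\end{enumerate}
\end{proposition}

The point is that $C_0$ does not depend on $N$. The number $\varepsilon_N$ may be as small as we like, since it only affects the scale at which the iteration starts.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\beta>\alpha$, we can fix $N\ge2$ such that $K\coloneqq N^{1/\alpha}$ satisfies $C_0NK^{-\beta}\le1$. For a large number $\Lambda$, define
\[
d_j\coloneqq\Lambda K^jd_X\andd\mu_j\coloneqq\varepsilon_N\Lambda^{\alpha Q}N^{jQ}\mu.
\]
Because $K^{\alpha Q}=N^Q$, condition~\eqref{eq:frostman} shows that sets of $d_j$-diameter at most $1$ have $\mu_j$-measure at most $\varepsilon_N$, for every $j\ge0$. Put $\varrho_0=7$ and $\varrho_{j+1}=N(\varrho_j-3)$. Then $\varrho_j\ge7$ and $N^{-j}\varrho_j=7-3\sum_{i<j}N^{-i}\ge1$.

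We construct continuous maps $f_j$ which satisfy (a) and (b) for $d_j$, $\mu_j$ and $\varrho_j$. Choose a finite $\frac12$-dense subset $\{z_i\}$ of $B(e,7)$. The measure $\mu$ has no atoms, so we can choose distinct points $x_i$ in its support. Since $G$ is homeomorphic to a Euclidean space, there is a continuous map $f_0$ with $f_0(x_i)=z_i$. For large $\Lambda$, it satisfies (a) by uniform continuity. Each set $f_0^{-1}(B(z_i,\frac12))$ has positive $\mu$-measure, so its $\mu_0$-measure exceeds $7^Q$ for large $\Lambda$. This gives (b), and we now fix $\Lambda$.

Given $f_j$, let $F_j$ be the map from Proposition~\ref{prop:refine}, and set $f_{j+1}\coloneqq\delta_N\circ F_j$. If $d_{j+1}(x,x')\le1$, then $d(f_{j+1}(x),f_{j+1}(x'))\le NC_0K^{-\beta}\le1$. The dilation $\delta_N$ multiplies distances by $N$ and Haar measure by $N^Q$, so (B) becomes (b) for $\mu_{j+1}$ and $\varrho_{j+1}$.

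By (A), the maps $u_j\coloneqq\delta_{N^{-j}}\circ f_j$ converge to a map $f$ with $d(f,u_j)\le2C_0N^{-j}$ everywhere. By (a),
\[
d(f(x),f(x'))\le(1+4C_0)K^{-j\alpha}\qquad\text{whenever }d_X(x,x')\le\Lambda^{-1}K^{-j}.
\]
As $X$ is compact, $f$ is $\alpha$-H\"older. For a compact set $S\subset B(e,1)$, condition (b) applied to $\delta_{N^j}S$ gives
\[
|S|\le\mu_0\{x:\dist(f(x),S)\le(1+2C_0)N^{-j}\}.
\]
Letting $j\to\infty$, we get $|S|\le\mu_0(f^{-1}(S))$. This proves the inequality between measures. It follows that the compact set $f(X)$ has full measure in $B(e,1)$, and so contains it.
\end{proof}

\subsection{Proof of the Refinement Proposition}

We will choose $F$ at random. The proof has four steps.
\begin{enumerate}
\item \textbf{Coupling.} We use (b) to match a part of $\mu$ with Haar measure, so that $x$ is only matched with points near $f(x)$.
\item \textbf{Random Collapse.} We define a random map which sends each $x$, with high probability, to one of finitely many independent random points $b_v$. The remaining points are placed by $\Phi$. Every outcome satisfies (A).
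\item \textbf{Exact Balance.} The remaining points disturb the uniform distribution slightly. A fixed point argument adjusts the laws of the $b_v$ so that the expected image of the measure is exactly Haar measure.
\item \textbf{Concentration.} Each independent choice affects a mass of at most $\varepsilon_N$. The local lemma gives an outcome for which all flows between small cells are close to their means, and this implies (B).
\end{enumerate}
Throughout, $C$ denotes constants depending only on $G$, $\beta$ and the doubling bound. The number $N$ enters only in the last step. We fix the partition of unity~\eqref{eq:pou} and a linear order on $V$.

\subsubsection{Coupling}
Let $\Omega$ be the union of the $1$-cells contained in $B(e,\varrho)$, so that $\Omega\supset B(e,\varrho-1)$. For each such cell $P$, let $X^P\coloneqq\{x:\dist(f(x),P)\le1\}$. By (b), every family of these cells satisfies $\sum|P|\le\mu(\bigcup X^P)$. Theorem~\ref{thm:hall} gives Borel functions $\rho_P\ge0$, vanishing outside $X^P$, such that
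\[
\rho\coloneqq\sum_P\rho_P\le1\andd\int\rho_P\,d\mu=|P|.
\]
It suffices to prove (B) for the smaller measure $\rho\mu$, and from now on we write $\mu$ for this measure. Where $\rho(x)>0$, define
\[
\chi(x,y)\coloneqq\sum_P\frac{\rho_P(x)}{\rho(x)}\,\frac{\one_P(y)}{|P|},
\]
and set $\chi=0$ elsewhere. Then, for $\mu$-almost every $x$ and every $y$,
\begin{align}\label{eq:coupling}
0\le\chi\le4^Q,\qquad\int\chi(x,y)\,dy=1,\qquad\int\chi(x,y)\,d\mu(x)=\one_\Omega(y).
\end{align}
Moreover, $\chi(x,y)=0$ unless $d(f(x),y)\le2$. We let $\gamma$ be the measure $\chi(x,y)\,d\mu(x)\,dy$ on $X\times G$.

\subsubsection{Random Collapse}
Let $0<\eta\le\frac12$; it will be fixed in the next step. Let $(\omega_v)_{v\in V}$ be independent and uniform on $[1,2]$. Define
\[
M(x)\coloneqq\max_v\omega_v\phi_v(x)\andd t_v(x)\coloneqq\frac{\big(\omega_v\phi_v(x)-(1-\eta)M(x)\big)_+}{\sum_u\big(\omega_u\phi_u(x)-(1-\eta)M(x)\big)_+}.
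\]
The denominator is at least $\eta M(x)\ge\eta/D$. Thus $t(x)=(t_v(x))_{v}$ is a probability vector, $t_v$ vanishes outside $X_v$, and
\begin{align}\label{eq:t_lip}
|t(x)-t(x')|\le C\eta^{-1}d_X(x,x').
\end{align}
We say that $x$ is \emph{undecided} if at least two of the numbers $t_v(x)$ are positive.

\begin{lemma}\label{lem:undecided}
Each point $x$ is undecided with probability at most $4D^2\eta$.
\end{lemma}

\begin{proof}
If $x$ is undecided, then there are $u\ne v$ with $x\in X_u\cap X_v$ and $\omega_u\in[(1-\eta)a,a]$, where $a=\omega_v\phi_v(x)/\phi_u(x)$. This interval can meet $[1,2]$ only if $a\le4$, and then its length is at most $4\eta$. Condition on $\omega_v$, and sum over the at most $D^2$ ordered pairs.
\end{proof}

Let $\cG$ be the set of families $g=(g_v)_{v\in V}$ of probability densities on $G$ such that $g_v$ is supported in $B(f(v),4)$ and $\|g_v\|_\infty\le2\cdot4^Q$. It is nonempty, and complete for the distance $\|g-g'\|\coloneqq\max_v\|g_v-g_v'\|_\infty$. Given $g\in\cG$, let $b_v$ be random points with laws $g_v$, independent of each other and of $\omega$. Define
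\[
F(x)\coloneqq\Phi\big(t(x);(b_v)_{v\in V}\big).
\]
By Lemma~\ref{lem:simplices}(1), the point $F(x)$ depends only on the pairs $(\omega_v,b_v)$ with $x\in X_v$. There are at most $D$ such indices. By (a), each of them satisfies $d(f(v),f(x))\le1$, so $g_v$ is supported in $B(f(x),5)$. If $d_X(x,x')\le1$, then $t(x)$ and $t(x')$ lie in a common face with at most $2D$ vertices, and the corresponding $b_v$ lie in $B(f(x),6)$. Lemma~\ref{lem:simplices}(3) and~\eqref{eq:t_lip} therefore give
\begin{align}\label{eq:F_bounds}
d(F(x),f(x))\le C\andd d(F(x),F(x'))\le C\eta^{-\beta}d_X(x,x')^\beta.
\end{align}
This is (A), provided that $\eta$ is chosen independently of $N$. We also obtain a constant $R$, independent of $\eta$ and $g$, such that $d(y,F(x))\le R$ whenever $\chi(x,y)>0$.

\subsubsection{Exact Balance}

\begin{lemma}\label{lem:balance}
There is an $\eta>0$, depending only on $G$, $\beta$ and the doubling bound, and there is a family $g\in\cG$, such that
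\[
\EE\,\mu(F^{-1}(S))=|S|\qquad\text{for all Borel sets }S\subset B(e,\varrho-2).
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: The decided mass.} Define
\[
c_v(y)\coloneqq\int\PP(t_v(x)=1)\,\chi(x,y)\,d\mu(x),\qquad m_v\coloneqq\int\PP(t_v(x)=1)\,d\mu(x),\qquad c\coloneqq\sum_vc_v.
\]
These do not depend on $g$. By~\eqref{eq:coupling}, the function $c_v$ has integral $m_v$ and is bounded by $4^Qm_v$. It is supported in $B(f(v),3)\cap\Omega$. By Lemma~\ref{lem:undecided}, we have $c\ge\frac12$ on $\Omega$ once $8D^2\eta\le1$. Let $\psi_v\coloneqq c_v/c$ on $\Omega$ and $\psi_v\coloneqq0$ elsewhere. Then
\begin{align}\label{eq:shares}
\sum_v\psi_v=\one_\Omega\andd 0\le\psi_v\le2c_v\le2\cdot4^Qm_v.
\end{align}

\textbf{Step 2: The undecided mass.} Let $\kappa_g$ be the measure on $G\times G$ defined by
\[
\kappa_g(A)\coloneqq\int\PP\big(x\text{ is undecided and }(y,F(x))\in A\big)\,d\gamma(x,y).
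\]
It is supported on pairs at distance at most $R$. Write $\pr_1$ and $\pr_2$ for the two marginals of a measure on $G\times G$. When $t_v(x)=1$ we have $F(x)=b_v$, which is independent of $\omega$. Hence
\begin{align}\label{eq:bookkeeping}
c+\pr_1\kappa_g=\one_\Omega\andd \EE\,F_\#\mu=\sum_vm_vg_v+\pr_2\kappa_g.
\end{align}

Condition on $\omega$. By Lemma~\ref{lem:density}, the law of $F(x)$ has density at most $C$. Replacing the factors $g_v$ by $g'_v$ one at a time, the same lemma shows that this density changes by at most $C\|g-g'\|$ when $g$ is replaced by $g'$. Now use Lemma~\ref{lem:undecided} and the last identity in~\eqref{eq:coupling}. We find that $\kappa_g$ has a density with respect to $dy\,dy'$, and
\begin{align}\label{eq:kappa}
\|\kappa_g\|_\infty\le C\eta\andd\|\kappa_g-\kappa_{g'}\|_\infty\le C\eta\,\|g-g'\|.
\end{align}

\textbf{Step 3: The return flow.} The undecided mass travels from $y$ to $y'$, and we compensate by moving decided mass from $y'$ back to $y$. This must be done in short steps, because the supports of the $g_v$ are not allowed to grow. Fix an integer $J$ such that $d(e,\xi^{1/J})\le1$ for all $\xi\in B(e,R)$. Let $\kappa_g^\flat$ be the sum over $i=1,\dots,J$ of the images of $\kappa_g$ under
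\[
(y,y')\longmapsto\big([y,y']_{i/J},\,[y,y']_{(i-1)/J}\big).
\]
This measure is supported on pairs at distance at most $1$. The sum telescopes, so that
\begin{align}\label{eq:telescope}
\pr_2\kappa_g^\flat-\pr_1\kappa_g^\flat=\pr_1\kappa_g-\pr_2\kappa_g.
\end{align}
In the variables $y$ and $\xi=y^{-1}y'$, we have $[y,y']_{i/J}=y\,\xi^{i/J}$. For fixed $\xi$, this is a right translation of $y$. Hence both marginals of $\kappa^\flat_g$ have densities at most $JR^Q\|\kappa_g\|_\infty$, and the same argument applies to $\kappa_g-\kappa_{g'}$. By~\eqref{eq:kappa}, for $l=1,2$,
\begin{align}\label{eq:flat}
\|\pr_l\kappa_g^\flat\|_\infty\le C_1\eta\andd\big\|\pr_l|\kappa_g^\flat-\kappa_{g'}^\flat|\big\|_\infty\le C_1\eta\,\|g-g'\|,
\end{align}
where $C_1$ is independent of $\eta$ and $|\cdot|$ denotes the total variation measure.\medskip

\textbf{Step 4: The fixed point.} We share the return flow among the indices $v$ according to its starting point. Let $\psi_v\kappa_g^\flat$ denote the measure $\psi_v(z)\,d\kappa_g^\flat(z,z')$. If $m_v>0$, define
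\begin{align}\label{eq:T}
(\cT g)_v\coloneqq\frac1{m_v}\Big(c_v-\pr_1(\psi_v\kappa_g^\flat)+\pr_2(\psi_v\kappa_g^\flat)\Big).
\end{align}
If $m_v=0$, let $(\cT g)_v$ be the uniform density on $B(f(v),1)$. We now fix $\eta$ so small that $8D^2\eta\le1$ and $8\cdot4^QC_1\eta\le1$.

The function in~\eqref{eq:T} has integral $1$ and is supported in $B(f(v),4)$. It is nonnegative, since
\[
\pr_1(\psi_v\kappa_g^\flat)=\psi_v\pr_1\kappa_g^\flat\le2C_1\eta\,c_v\le c_v.
\]
By~\eqref{eq:shares} and~\eqref{eq:flat}, it is at most $4^Q(1+2C_1\eta)\le2\cdot4^Q$. Thus $\cT$ maps $\cG$ to itself. The same two estimates give
\[
\|\cT g-\cT g'\|\le4\cdot4^QC_1\eta\,\|g-g'\|\le\tfrac12\|g-g'\|.
\]
Let $g$ be the fixed point of $\cT$. Multiply~\eqref{eq:T} by $m_v$ and sum over $v$, using $\sum_v\psi_v=\one_\Omega$. If a pair $(z,z')$ in the support of $\kappa_g^\flat$ has either member in $B(e,\varrho-2)$, then $z\in B(e,\varrho-1)\subset\Omega$. So the factor $\one_\Omega(z)$ has no effect on $B(e,\varrho-2)$. On this ball,~\eqref{eq:telescope} gives
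\[
\sum_vm_vg_v=c+\pr_1\kappa_g-\pr_2\kappa_g.
\]
By~\eqref{eq:bookkeeping}, the measure $\EE\,F_\#\mu$ has density $1$ there.
\end{proof}

We fix $\eta$ and $g$ as in the lemma. Then~\eqref{eq:F_bounds} determines $C_0$.

\subsubsection{Concentration}
Let $r\coloneqq1/(3N)$. For $r$-cells $p$ and $p'$, consider the random variables
\[
\Pi(p,p')\coloneqq\gamma\{(x,y):y\in p,\ F(x)\in p'\}\andd\Xi(p,p')\coloneqq\Pi(p,p')-\EE\,\Pi(p,p').
\]
They vanish unless $p$ meets $\Omega$ and $\dist(p,p')\le R$, which leaves finitely many pairs.

\begin{lemma}\label{lem:concentration}
Let $\theta>0$. If $\varepsilon_N$ is small enough in terms of $\theta$, $N$, $G$, $\beta$ and the doubling bound, then with positive probability $|\Xi(p,p')|\le\theta$ for all $p$ and $p'$.
\end{lemma}

\begin{proof}
Changing one pair $(\omega_v,b_v)$ changes $F$ only on $X_v$. It therefore changes $\Pi(p,p')$ by at most $\gamma(X_v\times p)$. Each of these numbers is at most $\mu(X_v)\le\varepsilon_N$, and their sum over $v$ is at most $D|p|\le D$. By Theorem~\ref{thm:efron} and Chebyshev's inequality,
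\[
\PP\big(|\Xi(p,p')|>\theta\big)\le D\varepsilon_N\theta^{-2}.
\]
The variable $\Pi(p,p')$ involves only points $x$ with $\dist(f(x),p)\le2$, and hence only indices $v$ with $\dist(f(v),p)\le3$. So it is independent of the whole family of variables $\Pi(\tilde p,\tilde p')$ with $\dist(p,\tilde p)>6$. The number of the other nontrivial pairs $(\tilde p,\tilde p')$ is bounded in terms of $Q$, $R$ and $N$. This bound does not involve $\varrho$ or the size of $V$. The claim now follows from Theorem~\ref{thm:lll}.
\end{proof}

We control the flows between cells, and not merely the mass of each cell, because this makes the error in the mass of a set proportional to its boundary.

\begin{proof}[Proof of Proposition~\ref{prop:refine}]
Take an outcome as in Lemma~\ref{lem:concentration}, for a value of $\theta$ to be chosen below. We have already proved (A). Let $S\subset B(e,\varrho-3)$ be Borel. Let $S_1$ be the union of the $r$-cells which meet $S$, and let $S_2$ be the union of the $r$-cells at distance at most $r$ from $S_1$. Every point of $S_2$ is within $3r=1/N$ of $S$. In particular, $S_2\subset B(e,\varrho-2)$.

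For each $p$, the sum $\sum_{p'}\Pi(p,p')=|p\cap\Omega|$ is deterministic, so $\sum_{p'}\Xi(p,p')=0$. Together with Lemma~\ref{lem:balance}, this gives
\begin{align}\label{eq:boundary}
\mu(F^{-1}(S_2))-|S_2|=\sum_{p\not\subset S_2,\ p'\subset S_2}\Xi(p,p')\ -\sum_{p\subset S_2,\ p'\not\subset S_2}\Xi(p,p').
\end{align}
Consider a pair which makes a nonzero contribution. A geodesic of length at most $R+1$ joins its two cells, so it runs from $S_2$ to the complement. Hence it contains a point of $S_2$ which is within distance $r$ of a point outside $S_2$. By the definition of $S_2$, the first of these points is not in $S_1$. Thus both cells of the pair are within distance $R+1$ of one cell of $S_2\setminus S_1$.

Suppose $S_2\setminus S_1$ consists of $k$ cells. We have shown that~\eqref{eq:boundary} has at most $C_Nk$ nonzero terms, where $C_N$ depends only on $Q$, $R$ and $N$. Choose $\theta\coloneqq(r/4)^Q/C_N$, which determines $\varepsilon_N$. By~\eqref{eq:cells}, the right side of~\eqref{eq:boundary} is at least $-k(r/4)^Q\ge-|S_2\setminus S_1|$. Therefore
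\[
\mu\{x:\dist(F(x),S)\le1/N\}\ge\mu(F^{-1}(S_2))\ge|S_1|\ge|S|,
\]
which is (B).
\end{proof}

\section{The Threshold for Heisenberg Groups}\label{sec:threshold}

In this section, we show that the range of exponents for $\He^n$ cannot be extended beyond $\frac{n+1}{n+2}$, and we apply our results to cubes.

\subsection{Blow-Ups of Space-Filling Maps}

A compact metric space is \emph{Ahlfors $q$-regular} if it carries a Borel measure for which every ball of radius $r\le1$ has measure comparable to $r^q$. Such a space is doubling, and the measure is comparable to $\cH^q$. Examples exist for all $q>0$: on $\{0,1\}^{\N}$, let two sequences which first differ in place $i$ have distance $2^{-i/q}$. Products carry the maximum metric.

At the critical exponent, a space-filling map has little room to overlap itself. The following lemma makes this precise, by an argument in the style of~\cite{david_semmes}.

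\begin{lemma}\label{lem:blowup}
Let $q>k$, let $Y$ be Ahlfors $(q-k)$-regular, and let $X=[0,1]^k\times Y$. Put $\alpha=q/Q$. If there is an $\alpha$-H\"older map $f:X\to G$ with $|f(X)|>0$, then there is an $\alpha$-H\"older map $g:\R^k\to G$ whose fibres have uniformly bounded cardinality.
\end{lemma}

\begin{proof}
Let $\mu$ be the product measure on $X$, which is Ahlfors $q$-regular, and let $H$ be the H\"older constant of $f$. By Theorem~\ref{thm:selection}, there is a Borel map $\sigma:f(X)\to X$ with $f\circ\sigma=\mathrm{id}$. The measure $\nu(A)\coloneqq|\sigma^{-1}(A)|$ is nonzero. For compact sets $A$, we have $\nu(A)\le|f(A)|\le C\mu(A)$ by~\eqref{eq:volume}. So $\nu$ has a bounded density with respect to $\mu$. Choose a Lebesgue point $z_0=(x_0,y_0)$ of this density at which its value $\rho_0$ is positive and $x_0\in(0,1)^k$.

The maps
\[
g_r(x)\coloneqq\delta_{r^{-\alpha}}\big(f(z_0)^{-1}f(x_0+rx,y_0)\big)
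\]
are $\alpha$-H\"older with constant $H$ and send $0$ to $e$. Along some sequence $r\to0$, they converge locally uniformly to an $\alpha$-H\"older map $g:\R^k\to G$.

Suppose that $g$ takes the same value at distinct points $x_1,\dots,x_M$. Fix $t>0$ smaller than half of every distance $|x_i-x_j|$ with $i\ne j$. Let $B_i$ be the ball in $X$ with centre $(x_0+rx_i,y_0)$ and radius $tr$. These balls are disjoint. As $z_0$ is a Lebesgue point, we have $\nu(B_i)\ge c\rho_0(tr)^q$ for all small $r$, where $c>0$ depends only on $X$. On the other hand, far enough along our sequence, $f(\bigcup_iB_i)$ lies in a single ball of radius $2H(tr)^\alpha$. Therefore
\[
Mc\rho_0(tr)^q\le\nu\Big(\bigcup_iB_i\Big)\le(2H)^Q(tr)^q,
\]
and so $M\le(2H)^Q/(c\rho_0)$.
\end{proof}

\subsection{The Obstruction}

We use the following theorem of Gromov~\cite[\S3.1]{gromov}; see~\cite{pansu} for an exposition.

\begin{theorem}[\cite{gromov}]\label{thm:gromov}
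A compact subset of $\He^n$ of topological dimension at least $n+1$ has Hausdorff dimension at least $n+2$.
\end{theorem}

\begin{theorem}\label{thm:obstruction}
Let $\alpha>\frac{n+1}{n+2}$ and $q=(2n+2)\alpha$. Let $Y$ be Ahlfors $(q-n-1)$-regular, and let $X=[0,1]^{n+1}\times Y$. Then $X$ is a compact doubling space with $\cH^q(X)>0$, but every $\alpha$-H\"older image of $X$ in $\He^n$ has measure zero.
\end{theorem}

\begin{proof}
The first assertion holds because $X$ is Ahlfors $q$-regular. If the second fails, then Lemma~\ref{lem:blowup} gives an $\alpha$-H\"older map $g:[0,1]^{n+1}\to\He^n$ with finite fibres. A continuous map of compact metric spaces with finite fibres does not lower topological dimension~\cite[Theorem VI 7]{hurewicz}. By Theorem~\ref{thm:gromov}, the image of $g$ has Hausdorff dimension at least $n+2$. By~\eqref{eq:volume}, this dimension is at most $(n+1)/\alpha<n+2$, a contradiction.
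\end{proof}

\subsection{Arnold's Problem}

\begin{corollary}\label{cor:arnold}
Let $\alpha=\frac m{2n+2}$. If $m\le2n$, then there is an $\alpha$-H\"older map $[0,1]^m\to\He^n$ whose image contains a ball. If $m\ge2n+1$, then every $\alpha$-H\"older map $[0,1]^m\to\He^n$ has an image of measure zero.
\end{corollary}

\begin{proof}
For every $n\ge1$,
\[
\frac{2n}{2n+2}<\frac{n+1}{n+2}<\frac{2n+1}{2n+2}.
\]
The first statement follows from Corollary~\ref{cor:main}. The second follows from Theorem~\ref{thm:obstruction} with $Y=[0,1]^{m-n-1}$.
\end{proof}

For squares, we can answer the question in every Carnot group.

\begin{corollary}\label{cor:square}
For every Carnot group $G$ with $Q\ge2$, there is a space-filling $\frac2Q$-H\"older map $[0,1]^2\to G$.
\end{corollary}

\begin{proof}
If $Q>2s$, then Corollary~\ref{cor:main} applies. For $s\ge2$, we have $\dim V_1\ge2$, so $Q\ge1+s(s+1)/2$. Hence $2\le Q\le2s$ only when $G=\R^2$ or $G=\He^1$. The first case is trivial, and the second is part of Corollary~\ref{cor:arnold}.
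\end{proof}

Finally, Lemma~\ref{lem:blowup} can also be applied below the threshold.

\begin{corollary}\label{cor:multiplicity}
If $\frac12<\alpha<\frac{n+1}{n+2}$, then there is an $\alpha$-H\"older map $\R^{n+1}\to\He^n$ whose fibres have uniformly bounded cardinality. If $\alpha>\frac{n+1}{n+2}$, then there is no such map.
\end{corollary}

\begin{proof}
In the first range, $q=(2n+2)\alpha$ exceeds $n+1$. Apply Corollary~\ref{cor:main} to $[0,1]^{n+1}\times Y$, with $Y$ Ahlfors $(q-n-1)$-regular, and then apply Lemma~\ref{lem:blowup}. The second statement was shown in the proof of Theorem~\ref{thm:obstruction}.
\end{proof}

\section{Conclusion and Outlook}

We have shown that a compact doubling space fills a Carnot group with the exponent dictated by its Hausdorff measure, as long as the group admits H\"older extension at some larger exponent. For Euclidean targets, this covers every exponent below $1$. For Heisenberg targets, it covers every exponent below the threshold $\frac{n+1}{n+2}$, which together with the obstruction decides Arnold's problem in all dimensions. The following questions are not answered here.

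\begin{itemize}
\item \textbf{The Threshold Exponent.} We have not determined whether Theorem~\ref{thm:intro_main} holds for $\He^n$ at $\alpha=\frac{n+1}{n+2}$. This value does not occur for cubes, since $2(n+1)^2/(n+2)$ is not an integer for $n\ge1$.
\item \textbf{Other Carnot Groups.} Theorem~\ref{thm:main} applies as soon as an extension property is known. Is the best extension exponent of a Carnot group always the threshold for the space-filling theorem, as it is for $\R^n$ and $\He^n$?
\item \textbf{Other Domains.} The proof of Theorem~\ref{thm:main} uses the doubling condition only through the partitions of unity in~\eqref{eq:pou}. What replaces positivity of Hausdorff measure for compact spaces which have no such partitions?
\end{itemize}

\appendix

\section{Results from Measure Theory and Probability}\label{apx:tools}

We state here the standard results used above, in the form in which we need them.

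\begin{theorem}[Frostman's lemma; \cite{howroyd}, {\cite[Theorem 8.17]{mattila}}]\label{thm:frostman}
Let $X$ be a compact metric space with $\cH^q(X)>0$. Then there is a nonzero Borel measure $\mu$ on $X$ with $\mu(A)\le(\diam A)^q$ for all Borel sets $A$.
\end{theorem}

\begin{theorem}[Borel selection; {\cite[Theorem 28.8]{kechris}}]\label{thm:selection}
Let $U$ and $W$ be Polish spaces, and let $A\subset U\times W$ be a Borel set whose sections $A_u$ are nonempty and compact. Then there is a Borel map $\sigma:U\to W$ with $\sigma(u)\in A_u$ for all $u$.
\end{theorem}

\begin{theorem}[Fractional marriage theorem]\label{thm:hall}
Let $X^1,\dots,X^k$ be measurable sets in a finite measure space $(X,\mu)$, and let $a_1,\dots,a_k\ge0$. Suppose that $\sum_{i\in I}a_i\le\mu(\bigcup_{i\in I}X^i)$ for every set of indices $I$. Then there are measurable functions $\rho_i\ge0$, vanishing outside $X^i$, such that $\sum_i\rho_i\le1$ and $\int\rho_i\,d\mu=a_i$.
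\end{theorem}

This is the max-flow min-cut theorem for the bipartite graph which joins each index $i$ to those atoms of the finite algebra generated by $X^1,\dots,X^k$ that lie in $X^i$.

\begin{theorem}[Efron--Stein inequality; {\cite[Section 3.2]{blm}}]\label{thm:efron}
Let $Z$ be a measurable function of finitely many independent random variables, and suppose that changing the $i$th variable changes $Z$ by at most $c_i$. Then the variance of $Z$ is at most $\sum_ic_i^2$.
\end{theorem}

\begin{theorem}[Lov\'asz local lemma; {\cite[Chapter 5]{alon_spencer}}]\label{thm:lll}
Consider finitely many events, each of probability at most $p$. Suppose that each is mutually independent of all but at most $k$ of the others, and that $3p(k+1)\le1$. Then with positive probability none of them occurs.
\end{theorem}

\end{document}
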